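# On Isomorphism and Elimination Trees under an Excluded Minor

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $n$-vertex graphs without a $K_h$ minor can be canonised, and hence tested for isomorphism, in time $2^{h^{O(1)}}\cdot n^{O(1)}$. The same holds for hypergraphs whose incidence graph has no $K_h$ minor. The previous bounds were $n^{\operatorname{polylog}h}$, due to Grohe, Neuen and Wiebking (2020), and $f(h)\cdot n^{O(1)}$ for a function $f$ not known to be computable, due to Lokshtanov, Pilipczuk, Pilipczuk and Saurabh (2022).

The proof does not use the graph minor structure theorem. We show that a subgroup of a direct power of $\mathrm{Sym}(t)$ acting on a connected $K_h$-minor-free graph has an orbit of size $2^{(h+t)^{O(1)}}$. Together with colour refinement, this yields isomorphism-invariant elimination trees whose bag size depends on $h$ only.

## 1 Introduction

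The Weisfeiler-Leman algorithm compares two structures by refining a colouring of their $k$-tuples. What it sees is well understood: it matches counting logic [10] and homomorphism counts from graphs of tree width at most $k$ [11, 12]. Böker [8] and Scheidt and Schweikardt [28] began to carry this theory over to hypergraphs. Scheidt [27] characterised homomorphism counts from hypergraphs with strict elimination forests of bounded height, and asked for the right refinement algorithm on hypergraphs. Aivasiliotis et al. [1] recently gave such an algorithm for relational structures.

All these tests only approximate isomorphism, and their parameter appears in the exponent of the running time. This leaves the question of when isomorphism itself can be decided with the parameter out of the exponent. In general, the problem can be solved in quasipolynomial time [3], and a recent preprint announces the bound $n^{O(\log n)}$ [17]. Bounding the hypertree depth of the input does not help, since adding one hyperedge that contains all vertices makes this depth 1. We therefore restrict the incidence graph, by excluding a minor.

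Ponomarenko [26] gave a polynomial-time isomorphism test for every fixed excluded minor, and Grohe [13] showed that the Weisfeiler-Leman algorithm of some bounded dimension suffices. Grohe, Neuen and Wiebking [15] reduced the running time for $K_h$-minor-free graphs to $n^{\operatorname{polylog}h}$. Lokshtanov, Pilipczuk, Pilipczuk and Saurabh [22] obtained a bound of the form $f(h)\cdot n^{O(1)}$. Their proof spans two manuscripts and rests on the structure theory of graph minors, and their function $f$ is not necessarily computable. Bounds of the form $2^{k^{O(1)}}n^{O(1)}$ were known in special cases, such as tree width $k$ [14, 21] and Euler genus $k$ [25].

**Contributions.** We canonise $K_h$-minor-free graphs in time $2^{h^{O(1)}}n^{O(1)}$ (Theorem 6.1). To the best of our knowledge, this is the first bound $f(h)\cdot n^{O(1)}$ with an explicit $f$. It gives polynomial time up to $h=(\log n)^{\varepsilon}$ for an absolute $\varepsilon>0$, which follows from neither [15] nor [22].

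The algorithm builds an elimination tree: it deletes a small invariant set of vertices and recurses on the components. Such recursions are known for bounded tree depth [9], but our trees have unbounded height. The difficulty is to find a small invariant set in *every* component that arises. Two new results achieve this.

1. A group that has a faithful action with small orbits also has a small orbit on every connected minor-free graph on which it acts (Theorem 4.1).
2. If colour refinement finds no small class in a component, then at most $h!$ permutations of the classes around that component remain possible (Lemma 5.3).

The second result restores the hypothesis of the first whenever the recursion gets stuck. Hence the bounds do not deteriorate with the height.

The individualisation of small colour classes goes back to [15, 26], and Lemma 2.3 is essentially from [15]. The use of clique separators follows [21]. Section 3 adapts the framework of Schweitzer and Wiebking [30] to groups with small orbits, a setting studied for hypergraphs in [2].

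**Organisation.** Section 2 fixes notation and treats equitable partitions and clique separators. Section 3 provides the group-theoretic subroutine. Section 4 proves the theorem on small orbits, and Section 5 uses it to construct elimination trees. Section 6 derives the main result, and Section 7 lists open questions.

## 2 Preliminaries

We let $[n]=\{1,\dots,n\}$. Logarithms are binary.

**Graphs and Hypergraphs.** Graphs are finite and simple, and may carry vertex colours. For a vertex set $C$, the set $N(C)$ consists of the vertices outside $C$ with a neighbour in $C$. Connected sets are non-empty, and components are identified with their vertex sets. A hypergraph is represented by its incidence graph, with one colour for vertices and one for hyperedges.

A $K_h$-minor-free graph on $n$ vertices has $O(h\sqrt{\log h}\cdot n)$ edges [18, 32]. Increasing $h$ to an absolute constant if necessary, we assume that $h\ge3$ and that

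$$\text{every $K_h$-minor-free graph on $n$ vertices has at most $h^2n$ edges.}\tag{1}$$

Among the minimum separators between two vertex sets, or between two non-adjacent vertices, a unique one is closest to the first. It can be computed in polynomial time.

A construction is *invariant* if it commutes with isomorphisms of its input. A *canonical form* of an $n$-vertex graph $G$ is a graph on $[n]$ that is isomorphic to $G$ and depends only on the isomorphism type of $G$.

**Groups and Labelling Cosets.** Maps are composed from left to right. For a $\Delta$-invariant set $U$, we write $\Delta^U$ for the group induced on $U$ and $\Delta_{(U)}$ for the pointwise stabiliser. Groups are given by generators, and we use the standard polynomial-time algorithms [31].

An *enumeration* of a set $X$ is a bijection $\rho\colon[|X|]\to X$. A *labelling coset* of $X$ is a set $\Lambda=\Delta\rho$ of enumerations, where $\Delta\le\mathrm{Sym}(|X|)$. The *group of $\Lambda$* is $\rho^{-1}\Delta\rho=\{\pi\in\mathrm{Sym}(X):\Lambda\pi=\Lambda\}$. Groups and cosets on ordered sets have unique encodings, obtained from lexicographically least transversals of a stabiliser chain. Hence they can be sorted, and our computations do not depend on the generators supplied.

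Let $\Delta\le\mathrm{Sym}(m)$ act on a set containing $x$. To *canonise $x$ under $\Delta$* means to compute an element $x^*$ of the orbit of $x$, depending only on $\Delta$ and this orbit, together with the coset
$$\kappa(x)=\{g\in\Delta:(x^*)^g=x\}.$$
Note that $\kappa(x^g)=\kappa(x)g$ for $g\in\Delta$.

A group is *$t$-restricted* if all its composition factors embed into $\mathrm{Sym}(t)$. This property passes to subgroups, quotients and extensions [23].

**Theorem 2.1** ([4, 5, 20])**.** *There is an $\omega=t^{O(1)}$ such that the following holds for every $t$-restricted $\Delta\le\mathrm{Sym}(m)$.*

1. *If $\Delta$ is primitive, then $|\Delta|\le m^\omega$.*
2. *Strings indexed by $[m]$ can be canonised under $\Delta$ in time $m^\omega$ times a fixed polynomial in the input length.*

### 2.1 Equitable Partitions

A partition $\Pi$ of $V(G)$ is *equitable* if, for all classes $Y,Y'$, every vertex of $Y$ has the same number $d(Y,Y')$ of neighbours in $Y'$. The orbits of a group of automorphisms are an example. The *quotient* $Q$ is the graph on $\Pi$ in which distinct $Y,Y'$ are adjacent if $d(Y,Y')>0$. Every walk in $Q$ lifts to $G$ from any vertex of its first class. Therefore:

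$$\text{if $\mathcal U\subseteq\Pi$ is connected in $Q$, then every component of $G[\textstyle\bigcup\mathcal U]$ meets every class of $\mathcal U$.}\tag{2}$$

In the next two lemmas, $G$ is $K_h$-minor-free and $Q$ is the quotient of an equitable partition.

**Lemma 2.2.** *$Q$ has no $K_{2h^2+2}$ minor.*

*Proof.* Otherwise, for every branch set $\mathcal U$, contract each component of $G[\bigcup\mathcal U]$, and delete all other vertices. By (2), the resulting minor has minimum degree at least $2h^2+1$. This contradicts (1). ∎

The next lemma is a variant of the separator theorem of Grohe, Neuen and Wiebking [15]. We include a proof.

**Lemma 2.3.** *Let $\mathcal U$ be a connected set of classes, each of size at least $2h^2$. Then $Q-\mathcal U$ does not contain $h$ disjoint paths, possibly of length $0$, each leading from a singleton class to a neighbour of $\mathcal U$.*

*Proof.* Suppose it does. By (2), the classes on the $i$-th path form a connected set $B_i$ of $G$. Moreover, there is a $Y_i\in\mathcal U$ all of whose vertices have a neighbour in $B_i$. Let $\mathcal T$ be a minimal subtree of $Q[\mathcal U]$ containing $Y_1,\dots,Y_h$. We find $h$ disjoint copies of $\mathcal T$ in $G$, each with one vertex in every class of $\mathcal T$. Together with the $B_i$, they form a $K_{h,h}$ minor, which contains a $K_h$ minor.

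This is trivial if $\mathcal T$ has one class. Otherwise, call the $Y_i$ and the classes of degree at least 3 in $\mathcal T$ *key classes*. They cut $\mathcal T$ into fewer than $2h$ paths, called *segments*. For $j=0,\dots,h$, we construct a $j$-set $S_Y\subseteq Y$ for every key class $Y$, such that every segment, with ends $Y$ and $Y'$ say, has $j$ disjoint lifts from $S_Y$ to $S_{Y'}$. As $\mathcal T$ is a tree, the union of these lifts consists of $j$ disjoint copies of $\mathcal T$.

Let the sets be given for some $j<h$, and put $p=2h^2$. Fix a segment. Direct the edges between its consecutive classes from $Y$ towards $Y'$, and give all vertices and edges capacity 1. Spreading $p$ units evenly over the edges between any two consecutive classes gives a flow $f$. It is feasible because all classes have size at least $p$. The $j$ lifts form an integral flow $g$.

Decompose $f-g$ into paths and cycles of the residual network of $g$. Under $f-g$, the set $Y\setminus S_Y$ supplies $p-jp/|Y|$ units, and $S_Y$ absorbs $j-jp/|Y|$ units. So paths of total weight at least $p-j$ lead from $Y\setminus S_Y$ to $Y'\setminus S_{Y'}$. Call the pair $(y,y')$ of ends of such a path *good*. Augmenting $g$ along the path gives $j+1$ disjoint lifts from $S_Y\cup\{y\}$ to $S_{Y'}\cup\{y'\}$.

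Divided by $p$, the path weights have marginals bounded by the uniform distributions on $Y$ and $Y'$. They thus extend to a coupling of these distributions in which the pair is good with probability at least $1-j/p$. Glue these couplings along $\mathcal T$ to choose one vertex in every key class. The probability that some segment receives a pair that is not good is at most $2h\cdot j/p<1$. Hence all sets $S_Y$ can be extended. ∎

### 2.2 Clique Separators

The following lemma supplies the starting points of our recursion.

**Lemma 2.4.** *Given a connected $K_h$-minor-free graph $G$, one can compute invariantly and in polynomial time a non-empty family of at most $n$ non-empty vertex sets, called* pieces, *and for every piece a non-empty family of at most $n^2$ subsets of size at most $h^4$, called its* seeds. *Every piece $Z$ has the following properties.*

1. *Every component $D$ of $G-Z$ satisfies $|N(D)|<h$, and some piece contains $N(D)$ and meets $D$.*
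2. *Let $C$ be a connected set with $|N(C)|<h$ that meets $Z$ and avoids some seed of $Z$. Then $N(C)$ contains two non-adjacent vertices that can be separated in $G$ by fewer than $h$ other vertices.*

*Proof.* Obtain $\widehat G$ from $G$ by joining any two vertices that cannot be separated by fewer than $h$ other vertices. The *atoms* of $\widehat G$ are its maximal connected induced subgraphs without a separating clique. By [19], there are at most $n$ atoms, they can be computed in polynomial time, and they are the bags of a tree decomposition of $\widehat G$.

Contract all edges of the decomposition tree whose two bags share at least $h$ vertices, and let the pieces be the resulting bags. Equivalently, we merge atoms along the transitive closure of the relation "share at least $h$ vertices", so the pieces are invariant. For every piece $Z$ and every clique $S$ of $\widehat G$ with $|S|<h$, the graph $\widehat G[Z\setminus S]$ is connected or empty.

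For (1), the nodes whose bags meet $D$ form a subtree that avoids the node of $Z$. All bags on the path from $Z$ to the nearest node of this subtree contain $N(D)$. Adjacent bags share fewer than $h$ vertices, so both claims follow.

We now define the seeds. If $|Z|\le h^4$, the only seed is $Z$. Otherwise, if $Z$ is not a clique of $\widehat G$, the seeds are its non-adjacent pairs in $\widehat G$.

In the remaining case, call distinct $v,w\in Z$ *close* if they are adjacent in $G$ or have neighbours in a common component of $G-Z$. Contract every such component into a uniformly random neighbour. Each close pair becomes an edge with probability at least $2/h$. By the bound on the number of edges, there are at most $h^3|Z|/2$ close pairs. Let $W_v$ be the set of vertices close to $v$. The seeds are the sets $W_v$ of size at most $h^3$, and we have just seen that there is one. Such a set separates $v$ from some other vertex of $Z$ in $G$. Since $Z$ is a clique of $\widehat G$, we get $|W_v|\ge h$.

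Suppose that (2) fails for a set $C$ avoiding the seed $W$. Then $N(C)$ is a clique of $\widehat G$. As $|N(C)|<h$, no edge of $\widehat G$ joins $C$ to a vertex outside $C\cup N(C)$. Hence $Z\subseteq C\cup N(C)$, and so $W\subseteq N(C)$. Thus $W$ is a clique of $\widehat G$ of size less than $h$. This forces $W=Z$, although $C$ meets $Z$. ∎

## 3 Canonising Objects under Groups with Small Orbits

Fix $t,L\ge2$. A permutation group is *tame* if it is $t$-restricted and all its orbits have size at most $L$. A labelling coset is tame if its group is.

The *objects over* a set $\Omega$ are built from elements of $\Omega$, constants, and tame labelling cosets of subsets of $\Omega$, by forming tuples and multisets. They are stored as directed acyclic graphs, so that sub-objects may be shared. Bijections act on objects in the obvious way and fix all constants. Objects over an ordered set can be compared lexicographically in polynomial time, by ranking their sub-objects from the bottom up.

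**Theorem 3.1.** *Given a tame labelling coset $\Theta$ of $\Omega$ and an object $x$ over $\Omega$, one can invariantly compute a labelling coset $\Theta_x\subseteq\Theta$ whose group is the stabiliser of $x$ in the group of $\Theta$. The running time is $L^{t^{O(1)}}$ times a fixed polynomial in the input length.*

*Proof.* Write $\Theta=\Delta\rho$. It suffices to canonise $x^{\rho^{-1}}$ under $\Delta$, because $\Theta_x=\kappa(x^{\rho^{-1}})\rho$ does not depend on the choice of $\rho$. So let $\Omega=[m]$. All choices of orbits and block systems below are made from the groups alone.

A *reduction* is a $\Delta$-equivariant map $f$ such that $x$ and $f(x)$ always have the same stabiliser in $\Delta$. In that case, $\kappa(f(x))$ can serve as $\kappa(x)$. We also use three standard operations, each of which is available under every subgroup of $\Delta$.

* *Tuples.* Canonise the first entry, move the tuple so that this entry is canonical, and continue under the stabiliser of this entry.
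* *Subgroups.* If $\Delta'$ has index $b$ in $\Delta$, canonise $x^g$ under $\Delta'$ for one element $g$ of each left coset. Take the least result, and unite the cosets $\kappa(x^g)g^{-1}$ that yield it. This costs $b$ calls.
* *Elements and cosets.* By Theorem 2.1, strings can be canonised one orbit at a time. This covers elements of $\Omega$. For a tame labelling coset $\Delta'\sigma$ of an $r$-subset of $\Omega$, canonise the graph of $\sigma$ as a string on $[r]\times\Omega$ under $\Delta'\times\Delta$, and project the result to $\Delta$. The orbits here have size at most $L^2$.

*Tables.* For $H\le\Delta$, a *table over $H$* is a partial map from the right cosets of $H$ in $\Delta$, its *keys*, to pairs consisting of a number and a labelling coset contained in $\Delta$. The group $\Delta$ acts on keys and entries by right multiplication. We move up and down between subgroups, in the manner of Schmalz's ladders [29], using two reductions.

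* *Refining* from $H$ to $H'\le H$ copies each entry to all cosets of $H'$ inside its key.
* *Coarsening* from $H$ to $J$ requires $H\trianglelefteq J$. For every coset $Jg$ containing a key, let $\tau_{Jg}$ be the part of the table with keys in $Jg$. Canonise $\sigma=(\tau_{Jg})^{g^{-1}}$ under $J$. This takes $|J:H|$ canonisations under $H$. As $H$ fixes all keys inside $J$, these are canonisations of tuples. The new entry at $Jg$ consists of the rank of $\sigma^*$ among all forms obtained, and the coset $\kappa(\sigma)g$.

The new entry does not depend on the representative $g$, and coarsening is equivariant. Every element of the new coset maps $\sigma^*$ to $\tau_{Jg}$. So an element $u$ that fixes the new table maps each $\tau_{Jg}$ to $\tau_{Jgu}$, and hence fixes the old table. Thus coarsening is a reduction.

We now reduce tables over $H$ to tables over $J$, with the new keys being the cosets that contain an old key, whenever there are $J$-invariant sets $U,O\subseteq\Omega$ with
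$$J_{(U\cup O)}\le H\le J\quad\text{and}\quad H^U=J^U.$$
The recursion on $(H,J,U,O)$ follows Luks [23].

1. If $|O|\le1$, then $H=J$ and there is nothing to do.
2. If $J$ has an orbit $O_1\subsetneq O$, let $J_1=HJ_{(U\cup O_1)}$. Recurse on $(H,J_1,U\cup O_1,O\setminus O_1)$ and then on $(J_1,J,U,O_1)$.
3. Otherwise, take a system of $k\ge2$ blocks in $O$ on which $J$ acts primitively, and let $J'$ be the kernel of this action. Put $H'=H\cap J'$ and $J''=\{g\in J':g|_U\in(H')^U\}$. By Theorem 2.1, $|H:H'|\le|J:J'|\le k^\omega$. Since $(H')^U\trianglelefteq H^U=J^U$, the group $J''$ is normal in $J$ and has index at most $k^{2\omega}$. Refine to $H'$, recurse on $(H',J'',U,O)$, and coarsen from $J''$ to $J$.

There are $O(m)$ recursive calls. Along any branch, the product of the numbers $k$ is at most $L$. So the number of keys never exceeds $L^\omega$ times the initial number. Starting with $(H,\Delta,\varnothing,\Omega)$, we reduce any non-empty table to a single entry within the required time.

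Finally, we canonise the sub-objects of $x$ from the bottom up. In a tuple or multiset, replace each member $z$ by the pair consisting of $\kappa(z)$ and the rank of $z^*$ among the canonical forms of the members. This is a reduction, by the argument given for coarsening. It settles tuples.

In a multiset, sort the pairs by their rank and by the subgroup $H$ of which $\kappa(z)$ is a right coset. The pairs of one kind form a table over $H$, in which the key $\kappa(z)$ has as its entry its multiplicity and $\kappa(z)$ itself. Reduce each table to a single entry and canonise the resulting tuple. ∎

## 4 Small Orbits in Graphs with an Excluded Minor

Call a finite group *$t$-bounded* if it has a faithful action whose orbits have size at most $t$. This property passes to subgroups. Throughout this section, $t\ge2$ and $T=t!$.

**Theorem 4.1.** *A $t$-bounded group that acts on a connected $K_h$-minor-free graph has a vertex orbit of size $2^{(h+t)^{O(1)}}$.*

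**Example 4.2.** The group $\mathbb Z_2^r$ is 2-bounded and acts transitively on the $r$-cube, so the excluded minor is needed. Let $q$ be the product of the primes up to $t$. Then $\mathbb Z_q$ is $t$-bounded and acts transitively on a cycle of length $q=2^{\Omega(t)}$. So the bound has to be exponential.

We first bound the diameter of $t$-bounded groups with few generators. This settles edge-transitive graphs, to which we then reduce the theorem. Let $\operatorname{diam}(\Gamma)$ be the largest diameter of a connected undirected Cayley graph of $\Gamma$. The first lemma uses arguments of Babai and Seress [6].

**Lemma 4.3.** *A $t$-bounded group $\Gamma$ with $k\ge 1$ generators satisfies $\operatorname{diam}(\Gamma)\le T^{O(k\log T)}$.*

*Proof.* There are at most $T^k$ homomorphisms from $\Gamma$ to $\mathrm{Sym}(t)$. So $\Gamma$ is a subdirect product of at most $T^k$ groups of order at most $T$. Choose a chief series in each of them, and pad these series to a common length of at most $\log T$. Intersecting their products with $\Gamma$ gives a normal series of $\Gamma$.

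A factor of this series projects either trivially or surjectively to each corresponding chief factor. It is therefore a subdirect product, and hence a direct product, of at most $s=T^k\lceil\log T\rceil$ simple groups of order at most $T$. For $N\trianglelefteq\Gamma$, Schreier's lemma gives
$$2\operatorname{diam}(\Gamma)+1\le(2\operatorname{diam}(N)+1)(2\operatorname{diam}(\Gamma/N)+1).$$
It thus suffices to bound the diameters of the abelian and the non-abelian part of each factor by $(sT)^{O(1)}$.

In the abelian part, every generating set has a generating subset of size at most $s$, and all elements have order at most $T$. So its diameter is at most $sT$.

In the non-abelian part, fix a simple factor $S_i$. For a set $I$ of other factors, we look for a short word that is non-trivial in $S_i$ and trivial on $I$. If $|I|\le1$, length $T^2$ suffices. Let $u$ and $v$ be such words of length at most $\ell$ for $I$ and $I'$. There is a word $w$ of length at most $T$ such that $u^w$ and $v$ do not commute in $S_i$. Then $[u^w,v]$ works for $I\cup I'$ and has length at most $4\ell+4T$.

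After $\lceil\log s\rceil$ doublings, we have a word of length $O(s^2T^2)$ that is non-trivial exactly in $S_i$. Every element of $S_i$ is a product of at most $T$ conjugates of this word by words of length at most $T$. So the diameter is $O(s^3T^3)$. ∎

**Lemma 4.4.** *There is an $L_0=2^{(h+t)^{O(1)}}$ such that every $t$-bounded group $\Gamma$ acting edge-transitively on a connected $K_h$-minor-free graph has a vertex orbit of size at most $L_0$.*

*Proof.* We may assume that the graph has an edge. Let $X$ be a smallest vertex orbit. If it is the only one, the graph has degree at most $2h^2$ by (1).

Otherwise, the graph is bipartite, with a second orbit $Y$ whose vertices have degree at most $2h^2$. Contract every vertex of $Y$ into a uniformly random neighbour. Two vertices of $X$ with a common neighbour become adjacent with probability at least $1/h^2$. By (1), there are at most $h^4|X|$ such pairs.

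In both cases, $X$ carries a connected $\Gamma$-invariant graph of degree at most $2h^4$ whose edges join vertices at distance at most 2 in the original graph. Fix $x\in X$, and for each of its neighbours in the new graph choose an element mapping $x$ to it. These elements generate a subgroup that is transitive on $X$, and a word of length $\ell$ in them moves $x$ by at most $2\ell$. By Lemma 4.3, any two vertices of $X$ have distance at most $\delta=2^{(h+t)^{O(1)}}$.

We show that $|X|\le h^4(\delta+1)^2$, using random paths as in [7]. Choose vertices $x_i$ and $z_{ij}=z_{ji}$, for distinct $i,j\in[h]$, independently and uniformly from $X$. Let $P_{ij}$ be a uniformly random shortest path from $x_i$ to $z_{ij}$. Its distribution is $\Gamma$-invariant, so it contains any given vertex with probability at most $(\delta+1)/|X|$.

If $i\ne i'$ and $\{i,j\}\ne\{i',j'\}$, then $P_{ij}$ and $P_{i'j'}$ are independent, and they meet with probability at most $(\delta+1)^2/|X|$. So if $|X|>h^4(\delta+1)^2$, all such pairs are disjoint in some outcome.

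In this outcome, for $i<j$, cut $P_{ij}$ just before its first vertex on $P_{ji}$. This keeps $x_i$, because $x_i$ also lies on a path $P_{il}$ with $l\ne j$. The sets $\bigcup_jP_{ij}$ are now connected, disjoint and pairwise adjacent. They form a $K_h$ minor, a contradiction. ∎

Passing to an edge-transitive minor, as we do next, is a technique also used in [15, 16].

**Lemma 4.5.** *Let a $t$-bounded group $\Gamma$ act on a connected $K_h$-minor-free graph without fixing a vertex. Then there is a connected set with at least $2$ and at most $L_0$ images under $\Gamma$, and these images are pairwise disjoint.*

*Proof.* Among the $\Gamma$-invariant partitions into connected sets that have no fixed part, take one with the fewest parts, and contract its parts. In the contracted graph, consider the subgraph spanned by one orbit of edges. Contracting its components as well gives fewer parts, so one of these components is fixed. As $\Gamma$ permutes them transitively, the subgraph is connected. Apply Lemma 4.4 to it. ∎

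*Proof of Theorem 4.1.* Let $\Gamma$ act on $G$, and suppose that all orbits have size at least $2h^2L_0^h$. For $i=0,\dots,h$, we construct a subgroup $\Gamma_i$ of index at most $L_0^i$, and disjoint connected $\Gamma_i$-invariant sets $B_1,\dots,B_i,C_i$, such that $C_i$ has a neighbour in each $B_j$. We start with $\Gamma_0=\Gamma$ and $C_0=V(G)$.

Let $i<h$. The group $\Gamma_i$ fixes no vertex. So Lemma 4.5, applied to $G[C_i]$, gives a family $\mathcal B$ of between $2$ and $L_0$ disjoint connected sets that $\Gamma_i$ permutes transitively.

Contract these sets in $G[C_i]$, take a minimal tree containing all of them, and let $B_{i+1}\in\mathcal B$ be a leaf. Then all other members of $\mathcal B$ lie in a single component $C_{i+1}$ of $G[C_i\setminus B_{i+1}]$. Let $\Gamma_{i+1}$ be the stabiliser of $B_{i+1}$ in $\Gamma_i$. It preserves $C_{i+1}$, and $C_{i+1}$ has a neighbour in $B_{i+1}$.

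Let $j\le i$. The set $N(B_j)\cap C_i$ is non-empty and $\Gamma_i$-invariant. A shortest path in $G[C_i]$ from this set to $\bigcup\mathcal B$ meets exactly one member of $\mathcal B$. After applying an element of $\Gamma_i$, this member is not $B_{i+1}$. The path then lies in $C_{i+1}$, so $C_{i+1}$ has a neighbour in $B_j$. This completes the construction.

Finally, contract $B_1,\dots,B_h$ and delete all other vertices outside $C_h$. The orbits of $\Gamma_h$ form an equitable partition of this minor. The classes in $C_h$ have size at least $2h^2$ and form a connected set with $h$ singleton neighbours. This contradicts Lemma 2.3. ∎

## 5 Invariant Elimination Trees

For this section, fix a connected $K_h$-minor-free graph $G$ on $n$ vertices, a piece $Z$ and a seed $W$ of $Z$. Let $t=2h^4$. Let $D$ be a connected set that meets $Z$ and satisfies $N(D)\subseteq Z$ and $|N(D)|<h$.

**Definition 5.1.** An *elimination tree* for $(D,Z)$ is a rooted tree in which every node $\nu$ has a *region* $C_\nu$ and a *bag* $X_\nu\subseteq C_\nu\cap Z$, subject to the following conditions.

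1. The root has region $D$, and all bags other than that of the root are non-empty.
2. The regions of the children of $\nu$ are the components of $G[C_\nu\setminus X_\nu]$ that meet $Z$.

The other components of $G[C_\nu\setminus X_\nu]$ are called *pendant* at $\nu$.

Such a tree has at most $n+1$ nodes. The neighbours of a region or of a pendant set lie in $N(D)$ and in the bags above it, and hence in $Z$. In particular, pendant sets are components of $G-Z$.

**Theorem 5.2.** *In time $2^{h^{O(1)}}n^{O(1)}$, one can compute an elimination tree for $(D,Z)$ with bags of size $2^{h^{O(1)}}$, and for every bag a labelling coset whose group is $t$-restricted. The construction is invariant as a function of $(G,Z,W,D)$.*

For $A\subseteq Z$, let $\Pi(A)$ be the coarsest equitable partition of $G$ in which $Z$ is a union of classes and every $\{a\}$ with $a\in A$ is a class. Let $Q(A)$ be its quotient. A class is *light* if it is contained in $Z$ and has at most $t$ vertices.

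A *symmetry* of $Q(A)$ is a permutation of the classes that preserves their sizes, the numbers $d(Y,Y')$, containment in $Z$, and the set $\{\{a\}:a\in A\}$. We observe that

$$\text{a symmetry that fixes every $\{a\}$ with $a\in A$ is the identity.}\tag{3}$$

Indeed, merging the classes along its cycles gives another equitable partition with the defining properties of $\Pi(A)$.

**Lemma 5.3.** *Let $\mathcal U$ be a connected set of classes of $\Pi(A)$, none of which is light.*

1. *If $\mathcal U$ has a class contained in $Z$, then all its classes have size at least $2h^2$.*
2. *The symmetries that preserve $\mathcal U$ induce at most $t!$ permutations of the light neighbours of $\mathcal U$. In the situation of (1), they induce at most $h!$.*

*Proof.* Suppose first that some $Y\in\mathcal U$ has fewer than $2h^2$ vertices. Then $Y$ lies outside $Z$. Let $\mathcal D$ be its component in the graph obtained from $Q(A)$ by deleting the classes in $Z$. Every component of $G[\bigcup\mathcal D]$ meets $Y$, so $\bigcup\mathcal D$ consists of fewer than $2h^2$ components of $G-Z$.

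By Lemma 2.4, the classes adjacent to $\mathcal D$ contain fewer than $2h^3\le t$ vertices in total. They are therefore light, and so $\mathcal U\subseteq\mathcal D$. Thus $\mathcal U$ has no class in $Z$ and at most $t$ light neighbours. This proves the first statement, and the second in this case.

Now suppose that all classes of $\mathcal U$ have size at least $2h^2$. In $Q(A)-\mathcal U$, let $\mathcal M$ be the minimum separator between $\{\{a\}:a\in A\}$ and $N(\mathcal U)$ that is closest to the former set. By Lemma 2.3 and Menger's theorem, $|\mathcal M|<h$. Let $\mathcal R$ be the component of $Q(A)-\mathcal M$ containing $\mathcal U$. It contains no class $\{a\}$ with $a\in A$, and $N(\mathcal U)\subseteq\mathcal R\cup\mathcal M$.

A symmetry $\gamma$ that preserves $\mathcal U$ also preserves $\mathcal M$ and $\mathcal R$. Suppose that it fixes every class of $\mathcal M$. Then the permutation that agrees with $\gamma$ on $\mathcal R$ and with the identity elsewhere is a symmetry. By (3), it is the identity. Hence the action of a symmetry on $N(\mathcal U)$ is determined by its action on $\mathcal M$. ∎

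Call a permutation group *shallow* if it is $t$-restricted and has a subgroup of index at most $t!$ whose orbits have size at most $t$. Subgroups of shallow groups are shallow.

**Lemma 5.4.** *Let $\mathcal C$ be a connected set of classes of $\Pi(A)$ containing a light class. Let $\Gamma$ be a shallow group acting by symmetries that preserve $\mathcal C$. Then some light class of $\mathcal C$ has a $\Gamma$-orbit of size $2^{h^{O(1)}}$.*

*Proof.* In $Q(A)[\mathcal C]$, contract every component of the subgraph formed by the classes that are not light. The result is connected and, by Lemma 2.2, has no $K_{2h^2+2}$ minor. Apply Theorem 4.1 to a $t$-bounded subgroup of index at most $t!$ in $\Gamma$. This gives a vertex whose $\Gamma$-orbit has size $2^{h^{O(1)}}$.

If this vertex is a light class, we are done. Otherwise it is a contracted set $\mathcal U$, which has a light neighbour $Y\in\mathcal C$. By Lemma 5.3, the orbit of $Y$ is at most $t!$ times as large as that of $\mathcal U$. ∎

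*Proof of Theorem 5.2.* Every node other than the root receives from its parent a *base* $(A,\Theta)$. If the node has region $C$, the base satisfies the following conditions.

* **(A)** $A\subseteq Z\setminus C$, and $\Theta$ is a labelling coset of $A$ with a shallow group.
* **(B)** Every vertex of $N(C)$ lies in a light class of $\Pi(A)$.

The root has the bag $W\cap D$, with all enumerations as its coset. Its children receive $A=N(D)\cup(W\cap D)$ with all enumerations. As $|A|\le t$, both conditions hold.

*Induced cosets.* Consider a region $C$ with base $(A,\Theta)$. We run colour refinement, using objects over $A$ as colours. Let $\chi_0(v)=v$ for $v\in A$. For all other $v$, let $\chi_0(v)$ be a constant that records whether $v\in Z$. Let $\chi_{i+1}(v)$ be the pair consisting of $\chi_i(v)$ and the multiset of all $\chi_i(w)$ for neighbours $w$ of $v$. Both $\chi_n$ and $\chi_{n+1}$ define the partition $\Pi(A)$.

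Let $x$ be the multiset that has, for every vertex $v$, a triple recording $\chi_{n+1}(v)$, whether $v\in C$, and whether $v\in N(C)$. With shared sub-objects, $x$ has polynomial size. Shallow groups have orbits of size at most $t\cdot t!$. So Theorem 3.1 computes $\Theta_x$ in time $2^{h^{O(1)}}n^{O(1)}$.

Let $\Gamma$ be the group of $\Theta_x$. It is shallow, and it permutes the colours that occur. Since $\chi_{n+1}$ records the numbers $d(Y,Y')$, the group $\Gamma$ acts on $Q(A)$ by symmetries. It also preserves the numbers $|Y\cap C|$ and $|Y\cap N(C)|$.

Every $\rho\in\Theta_x$ turns the colours into objects over $[|A|]$ and thereby orders the classes. These orders form a single $\Gamma$-orbit. In particular, ordering the $\Gamma$-orbits of classes by their first members does not depend on $\rho$.

Let $X$ be a set that is covered by light classes and for which $\Gamma$ preserves the numbers $|Y\cap X|$. The *induced coset* of $X$ consists of all enumerations that list $X$ class by class, following one of these orders. Its group is an extension of $\prod_Y\mathrm{Sym}(Y\cap X)$ by the group that $\Gamma$ induces on the classes meeting $X$. It is therefore $t$-restricted, and generators for it can be computed in polynomial time.

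*Choosing the bag.* Let $\mathcal C$ denote the set of classes of $\Pi(A)$ that meet $C$. It is connected and $\Gamma$-invariant, and it has a class contained in $Z$. We proceed in three steps.

**Step 1.** If $\mathcal C$ has no light class, replace the base by $N(C)$ with its induced coset. Then recompute $\Pi(A)$, $\Gamma$ and $\mathcal C$.

We check that the new base is valid. By (B), the old classes meeting $N(C)$ are light neighbours of the old set $\mathcal C$. By Lemma 5.3, the old group $\Gamma$ induces at most $h!$ permutations of them. So the group of the induced coset is shallow, which is (A). Condition (B) holds because the vertices of $N(C)$ are now singleton classes inside $Z$.

**Step 2.** If $\mathcal C$ now has a light class, consider the $\Gamma$-orbits of light classes in $\mathcal C$, and take the first one of minimum size. The bag $X$ consists of the vertices of $C$ in these classes, and it is given its induced coset. By Lemma 5.4, $|X|\le2^{h^{O(1)}}$. The children inherit the current base. Their neighbours lie in $N(C)\cup X$, so (A) and (B) hold.

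**Step 3.** Otherwise, $A=N(C)$ and $\mathcal C$ still has no light class. By Lemma 5.3, all classes of $\mathcal C$ have size at least $2h^2$. Every vertex of $N(C)$ is a singleton neighbour of $\mathcal C$, so Lemma 2.3 gives $|N(C)|<h$.

Since $C$ avoids $W$, Lemma 2.4 yields non-adjacent $a,b\in N(C)$ that can be separated by fewer than $h$ vertices. For every such ordered pair, take the minimum separator closest to $a$. It meets $C$, because $C$ is connected and has neighbours $a$ and $b$. Let $S$ be the set of vertices of $C$ in these separators. Then $0<|S|<h^3$.

Obtain the bag $X$ from $S$ by replacing every $v\in S\setminus Z$ with $N(D_v)\cap C$, where $D_v$ is the component of $G-Z$ containing $v$. This set has fewer than $h$ elements. It is non-empty, because $C$ is connected and meets $Z$. Hence $\varnothing\ne X\subseteq C\cap Z$ and $|X|<h^4$. The coset of $X$ consists of all enumerations. The children receive $N(C)\cup X$ with all enumerations. This set has at most $t$ elements, so (A) and (B) hold.

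Every step is invariant. There are at most $n+1$ nodes, and each of them calls Theorem 3.1 at most twice. ∎

## 6 Main Result

It remains to canonise along the elimination trees.

**Theorem 6.1.** *There is a deterministic algorithm that, given $h$ and a vertex-coloured $K_h$-minor-free graph on $n$ vertices, computes a canonical form of the graph in time $2^{h^{O(1)}}\cdot n^{O(1)}$. Both constants are absolute.*

Let $t=2h^4$. Let $L=2^{h^{O(1)}}$ be at least $t$ and at least the bag size in Theorem 5.2. Tameness refers to these values.

Let $C$ and $U$ be disjoint vertex sets with $N(C)\subseteq U$. A *summary* of $(C,U)$ is a pair $(F,\Lambda)$ with the following properties: $F$ is a coloured graph on $[|U|+|C|]$, $\Lambda$ is a tame labelling coset of $U$, and every member of $\Lambda$ extends to an isomorphism from $F$ to $G[U\cup C]$.

**Lemma 6.2.** *Let $X\subseteq C$, and let $C_1,\dots,C_r$ be the components of $G[C\setminus X]$. Suppose that we are given summaries $(F_i,\Lambda_i)$ of pairs $(C_i,U_i)$ with $U_i\subseteq U\cup X$, and a tame labelling coset $\Theta$ of $U\cup X$ whose members list $U$ first. Then a summary of $(C,U)$ can be computed invariantly in time $2^{h^{O(1)}}n^{O(1)}$.*

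*Proof.* Let $x$ be the object consisting of the coloured graph $G[U\cup X]$ and the multiset of the pairs $(F_i,\Lambda_i)$, with each $F_i$ treated as a constant. Compute $\Theta_x$ by Theorem 3.1. The object $x^{\rho^{-1}}$ is the same for all $\rho\in\Theta_x$. It consists of a graph on $[|U\cup X|]$ and a multiset of pairs $(F_i,\Lambda_i^*)$.

Go through these pairs in lexicographic order. For each, glue a fresh copy of $F_i$ to the graph along the least member of $\Lambda_i^*$, and number the new vertices consecutively. Call the result $F$, and let $\Lambda$ consist of the restrictions of the members of $\Theta_x$ to $[|U|]$.

Every $\rho\in\Theta_x$ matches the pairs $(F_i,\Lambda_i^*)$ with the given summaries. Each gluing map, followed by $\rho$, lies in the coset of the matching summary, and so extends to an isomorphism on its copy of $F_i$. There are no edges between distinct components, so these extensions combine to an isomorphism from $F$ to $G[U\cup C]$. ∎

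*Proof of Theorem 6.1.* We may assume that $G$ is connected, since the canonical forms of the components can be sorted. Compute the pieces and seeds of Lemma 2.4. Let $\mathcal D$ consist of $V(G)$ and all components of the graphs $G-Z$, where $Z$ is a piece. Then $|\mathcal D|\le n^2+1$. We invariantly compute a summary of $(D,N(D))$ for every $D\in\mathcal D$, in order of increasing size.

A *choice* for $D$ is a piece $Z$ that contains $N(D)$ and meets $D$, together with a seed of $Z$. By Lemma 2.4, there is at least one choice, and there are at most $n^3$. For each choice, compute the elimination tree of Theorem 5.2.

For a node $\nu$, let $U_\nu$ be the union of $N(D)$ and the bags of the proper ancestors of $\nu$. Let $\Theta_\nu$ consist of the enumerations of $U_\nu\cup X_\nu$ that first list $N(D)$ in any order, and then the bags from the root down to $\nu$, each according to its coset. Its group is a direct product of $t$-restricted groups of degree at most $L$. So $\Theta_\nu$ is tame, whatever the depth of $\nu$.

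Every pendant set at $\nu$ is a member of $\mathcal D$ smaller than $D$, so its summary is already known. Applying Lemma 6.2 from the leaves upwards gives a summary of $(C_\nu,U_\nu)$ for every $\nu$. At the root, this is a summary of $(D,N(D))$.

Let $F$ be the least graph obtained from any choice. Let $\Lambda$ be the smallest labelling coset that contains the cosets of all choices yielding $F$. The enumerations of $N(D)$ that extend to an isomorphism from $F$ to $G[N(D)\cup D]$ form a labelling coset, so they include $\Lambda$. Moreover, $\Lambda$ is tame because $|N(D)|<h$. Hence $(F,\Lambda)$ is a summary of $(D,N(D))$. It is invariant because the set of choices is.

For $D=V(G)$, the graph $F$ is a canonical form of $G$. In total, Theorem 5.2 and Lemma 6.2 are applied $n^{O(1)}$ times. ∎

Two hypergraphs are isomorphic if, and only if, their coloured incidence graphs are. This gives the following corollary.

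**Corollary 6.3.** *Hypergraphs with $n$ vertices and $m$ hyperedges whose incidence graph has no $K_h$ minor can be canonised, and tested for isomorphism, in time $2^{h^{O(1)}}(n+m)^{O(1)}$.*

No bound on the size of the hyperedges or on the degree is needed.

## 7 Final Remarks

We have shown that excluding $K_h$ as a minor makes isomorphism fixed-parameter tractable with the explicit dependence $2^{h^{O(1)}}$. Since vertex colours are allowed, the usual reductions [24] also give an isomorphism, if there is one, and generators of the automorphism group within the same bound. The only fact about excluded minors that we took from the literature without proof is the bound (1) on the number of edges. We have not tried to optimise the polynomial in $h$, and for large $h$ the bound $n^{\operatorname{polylog}h}$ of [15] remains the better one.

**Further Research.** It would be interesting to know whether the two bounds can be combined into $2^{\operatorname{polylog}h}\cdot n^{O(1)}$. By Example 4.2, sharpening Theorem 4.1 is not enough for this, so long cyclic symmetries would need separate treatment. A second question concerns graphs that exclude $K_h$ only as a topological subgraph. Lemma 5.3 and Theorem 4.1 both rely on contracting connected sets, and we do not know what should replace them there.
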